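\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathsf N}\newcommand{\Lift}{\mathsf L}\newcommand{\LWE}{\mathsf{LWE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bX}{\bm X}\newcommand{\bB}{\bm B}\newcommand{\bC}{\bm C}
\newcommand{\bE}{\bm E}\newcommand{\bU}{\bm U}\newcommand{\bI}{\bm I}
\newcommand{\bS}{\bm\Sigma}\newcommand{\bG}{\bm\Gamma}\newcommand{\bO}{\bm\Omega}
\newcommand{\bx}{\bm x}\newcommand{\by}{\bm y}\newcommand{\bz}{\bm z}
\newcommand{\bt}{\bm t}\newcommand{\bu}{\bm u}\newcommand{\bv}{\bm v}
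\newcommand{\bw}{\bm w}\newcommand{\bb}{\bm b}\newcommand{\bc}{\bm c}
\newcommand{\be}{\bm e}\newcommand{\bg}{\bm g}\newcommand{\bxi}{\bm\xi}
\newcommand{\ts}{\bm\theta^*}\newcommand{\that}{\widehat{\bm\theta}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Hardness of sparse regression with general Gaussian designs,\\ with applications to hypothesis testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under a Gaussian design, the Lasso estimates an $s$-sparse vector in dimension $p$ from about $2s\log(p/s)$ observations. When the noise is small, exhaustive search needs little more than $s$. The difference is widely believed to reflect a computational barrier. For the isotropic design, the evidence has so far concerned restricted families of algorithms.

We prove that there is a barrier for all polynomial-time methods, under the learning with errors assumption. For polynomial sparsity, this assumption follows from the worst-case quantum hardness of approximate lattice problems. For every well-conditioned covariance, including the identity, and for $s\le p^{1/2-\eps}$, no efficient test can tell the response from pure noise when
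\[
n\le (2-\eps)\,\frac{s\log(p/s)}{\log(s\log p)} .
\]
This holds at any polynomially large signal-to-noise ratio. For polylogarithmic sparsity, under the subexponential form of the assumption, the bound matches the Lasso up to a factor $O(\log\log p)$.

As an application, we prove a sharp lower bound on the length of efficiently computable confidence intervals for one coefficient in this range. They can be polynomially longer than the intervals obtained by exhaustive search.
\end{abstract}

\section{Introduction}

When a statistical method fails, there are three possible reasons. The data may be uninformative, a better method may exist, or the information may be present but too costly to extract. In high dimensions the third reason is believed to be common, and it is the hardest one to establish.

Sparse regression is the standard example. We observe $\bX\in\R^{n\times p}$, with independent rows $\bx_i\sim\N(0,\bS)$, and
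\begin{equation}\label{eq:model}
\by=\bX\ts+\sigma\bz,\qquad \bz\sim\N(0,\bI_n),
\end{equation}
where $\bz$ is independent of $\bX$ and $\ts$ has at most $s$ nonzero entries. The Lasso minimizes $\|\by-\bX\bm\theta\|_2^2$ plus a multiple of $\|\bm\theta\|_1$. Best subset selection,
\begin{equation}\label{eq:bs}
\that_{\rm BS}\in\arg\min\big\{\|\by-\bX\bm\theta\|_2:\ \|\bm\theta\|_0\le s\big\},
\end{equation}
searches over $\binom ps$ supports.

\paragraph{The sample size required by the Lasso.}
For $\bS=\bI_p$, $\ell_1$ methods recover $\ts$ stably above the Donoho--Tanner transition, which is at $n=(2+o(1))s\log(p/s)$ when $s=o(p)$ \cite{DT09,CRPW12}. For well-conditioned $\bS$, a constant multiple of this sample size suffices \cite{BLT18}. In the proportional regime, Celentano, Montanari and Wei \cite{CMW23} determined the distribution of the Lasso for general $\bS$ at all sample sizes above the transition, and used it to construct confidence intervals. They also asked what happens below the transition, and proved that the risk of the Lasso is unbounded there.

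That negative result concerns one estimator. If the noise is small, best subset selection is accurate with only $(1+\eps)s$ observations; see \cite{Ver12,WV12,RXZ21} and Proposition~\ref{prop:bs}. The question is whether any fast method can do the same.

\paragraph{Evidence for a computational barrier.}
For isotropic designs, the evidence comes from particular classes of methods. It includes the overlap gap property of Gamarnik and Zadik \cite{GZ22}, lower bounds for first-order methods \cite{CMW20}, and lower bounds for low-degree polynomials \cite{BEH22}. Some of these results identify sharp thresholds within their class. They do not exclude other algorithms, and lattice reduction does solve the problem for discrete signals when the noise is exponentially small \cite{ZG18}.

Reductions exclude all efficient algorithms, but the known ones change the problem. They use worst-case ill-conditioned matrices \cite{ZWJ14}, mixtures or corruptions \cite{BB20}, or ill-conditioned Gaussian designs \cite{BDT24,KKMR24}. The closest work is by Gupte, Vafa and Vaikuntanathan \cite{GVV24}. They derive hardness from lattice problems for certain ill-conditioned Gaussian designs, and for nearly isotropic designs when $\ts$ is not identifiable. Computational barriers for testing linear functionals with general loadings are studied in \cite{XH26}.

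We give a reduction to model \eqref{eq:model} itself, with any prescribed well-conditioned $\bS$, at sample sizes where $\ts$ is identifiable. To our knowledge, this is the first statistical--computational gap for the isotropic model that rests on a standard worst-case assumption.

\paragraph{Techniques from lattice cryptography.}
The reduction starts from learning with errors (LWE) \cite{Reg09}. It replaces a random matrix by a pseudorandom one that loses information, an idea due to \cite{PW08,GKPV10,MP13}. It turns uniform variables into Gaussian ones by sampling from lattice cosets, as in \cite{GVV22}, with the sequential sampler of \cite{Kle00,GPV08}. These tools have been applied to responses that are reduced modulo one, as in continuous LWE \cite{BRST21,GVV22}. Regression has no modulus. Our main observation is that a sparse signal has enough entropy to hide the unreduced response as well. We prove this with a sharp constant by a truncated second-moment argument, related to the one in \cite{RXZ21}.

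\paragraph{Notation.}
Vectors and matrices are in boldface. We write $\ip{\bu}{\bv}_{\bS}=\bu^\top\bS\bv$, with norm $\|\cdot\|_{\bS}$, and $\varphi_{\bG}$ for the density of $\N(0,\bG)$. The standard normal distribution function is $\Phi$. We set $\Z_q=\Z/q\Z$ and $\T=\R/\Z$, and $e^{\pm x}$ denotes a number in $[e^{-x},e^x]$. All parameters may depend on $p$, and limits are taken as $p\to\infty$.

\section{A glimpse of the results}

Let $\pi_s$ be the uniform law on vectors with exactly $s$ nonzero entries, each equal to $\pm s^{-1/2}$. Let $\PP_1$ be the law of $(\bX,\by)$ in model \eqref{eq:model} with $\ts\sim\pi_s$. We compare it with the \emph{pure-noise model} $\PP_0$, which has the same design and
\[
\by=\tau\bz,\qquad \tau^2=1+\sigma^2 .
\]
For small $\sigma$, the covariates explain almost all of the variance of $\by$ under $\PP_1$, and none of it under $\PP_0$. Our main result is that efficient methods cannot distinguish the two models below the sample size
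\begin{equation}\label{eq:nstar}
n_*:=\frac{2s\log(p/s)}{\log(s\log p)} .
\end{equation}

\paragraph{Role of the threshold.}
The entropy of $\ts$ is about $s\log(p/s)$. A response recorded to precision $(s\log p)^{-1/2}$, slightly finer than one coefficient, carries about $\frac12\log(s\log p)$ nats. The threshold $n_*$ is the ratio of these two numbers. Exhaustive search succeeds below $n_*$ by using further digits of $\by$, and we show that efficient methods cannot do so. The table gives the sample sizes, to leading order, for $\bS=\bI_p$ and $\sigma=p^{-A}$ with $A$ large.

\begin{center}
\begin{tabular}{lccc}
\hline
Sparsity & Exhaustive search & Lower bound $n_*$ & Lasso\\ \hline
\rule{0pt}{4.5ex}$s=(\log p)^C$ & $(1+\eps)s$ & $\dfrac{2s\log p}{(C+1)\log\log p}$ & $2s\log p$\\[2.5ex]
$s=p^a$, $a<1/2$ & $(1+\eps)s$ & $\dfrac{2(1-a)}{a}\,s$ & $2(1-a)s\log p$\\[2ex] \hline
\end{tabular}
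\end{center}

\begin{itemize}
\item \textbf{Estimation.} Below $n_*$, every efficient estimator is asymptotically orthogonal to $\ts$.
\item \textbf{Inference.} The debiased Lasso has effective noise variance $\sigma^2+\|\that-\ts\|_{\bS}^2$ \cite{CMW23}. Below $n_*$, no efficient confidence interval improves on the value $\sigma^2+\|\ts\|_{\bS}^2$ that corresponds to $\that=0$.
\item \textbf{What is not proved.} The bound $n_*$ falls short of the Donoho--Tanner transition by the factor $\log(s\log p)$. When $s\asymp n\asymp p$, we obtain a gap only for integer-valued signals. Hardness all the way up to the transition remains open.
\end{itemize}

\section{Preliminaries}

\paragraph{Efficient procedures.}
A test, estimator or interval is \emph{efficient} if randomized Boolean circuits of size $p^{O(1)}$ compute it from the binary digits of the data. The circuits may depend arbitrarily on $n,p,s,\sigma$ and $\bS$. This covers every polynomial-time algorithm that is given these parameters.

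Our reductions use only matrix arithmetic and sampling from univariate continuous and discrete Gaussian laws. We describe them with exact real numbers. To feed a circuit of size $T$, it suffices to run them with $(T+p)^{O(1)}$ digits. Each real input to the circuit has a density bounded by $p^{O(1)}$, so the digits that it reads are then correct except with probability $2^{-p}$.

\paragraph{Learning with errors.}
Fix integers $\ell,q,m$ and a noise level $\alpha>0$. Let $\bB\in\Z_q^{m\times\ell}$, $\bc\in\Z_q^\ell$ and $\bu\in\T^m$ be uniform, and let $\bxi\sim\N(0,\alpha^2\bI_m)$, all independent. The \emph{advantage} of a circuit $D$ is
\[
\Big|\PP\big(D(\bB,\ \bB\bc/q+\bxi \bmod 1)=1\big)-\PP\big(D(\bB,\bu)=1\big)\Big| .
\]
For a sequence $\ell=\ell(p)$, we consider the following hypothesis.

\begin{quote}
$\LWE(\ell)$: For every constant $K$ and all large $p$, if $m,q,1/\alpha\le p^K$ and $\alpha q\ge\sqrt\ell$, then every circuit of size $p^K$ has advantage at most $p^{-K}$.
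\end{quote}

If $\ell\ge p^a$ for a constant $a>0$, this is the usual LWE assumption with polynomial modulus. Suppose that it fails. Then, by the worst-case reductions of \cite{Reg09,PRS17}, for infinitely many $\ell$ there are polynomial-size quantum circuits that solve GapSVP and SIVP within a polynomial factor on every lattice of dimension $\ell$.

The usual subexponential assumption states that, for some $c>0$, the same holds with $2^{\ell^c}$ in place of $p^K$. It implies $\LWE(\ell)$ whenever $\ell\ge(\log p)^C$ with $C>1/c$.

\paragraph{Assumptions.}
Fix constants $\kappa\ge1$, $A>0$ and $\eps\in(0,1/2)$.
\begin{enumerate}
\item[(A1)] (a) The covariance has unit diagonal and $\kappa^{-1}\bI_p\preceq\bS\preceq\kappa\bI_p$. (b) The noise level satisfies $p^{-A}\le\sigma\le1$.
\item[(A2)] (a) The sparsity satisfies $s\to\infty$ and $s\le p^{1/2-\eps}$. (b) The sample size satisfies $n\le(1-\eps)n_*$.
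\end{enumerate}
The unit diagonal is only a normalization, since rescaling columns preserves sparsity. Some restriction like (A2)(a) is needed for detection, because for $\bS=\bI_p$ a quadratic statistic detects the signal once $n\gg\sqrt p$ \cite{ITV10}.

\section{Main results}

\subsection{Hardness of detection}

The reduction in the next theorem is unconditional. Only its last sentence uses the hypothesis.

\begin{theorem}\label{thm:main}
Assume (A1) and (A2), and set
\[
\ell=\lfloor s/\log s\rfloor,\qquad q=\lceil p^{A+3}\rceil,\qquad \alpha=p^{-A-2}.
\]
Let $\psi$ be a test computed by a circuit of size $T$, and put $\gamma=|\PP_1(\psi=1)-\PP_0(\psi=1)|$. Then some circuit of size $(T+p)^{O(1)}$ has advantage at least
\[
\frac{\gamma-o(1)}{2p+2}
\]
against LWE with parameters $(\ell,q,\alpha)$ and $m=n$. In particular, under $\LWE(\ell)$, every efficient test has $\gamma\to0$.
\end{theorem}

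The proof is in Section~\ref{sec:pfmain}. The reduction uses $\psi$ as a black box, so it also applies to quantum tests if LWE is hard for quantum circuits.

\subsection{Hardness of estimation}

\begin{corollary}\label{cor:est}
Assume (A1), (A2) and $\LWE(\lfloor s/\log s\rfloor)$. Under $\PP_1$, every efficient estimator $\that$ satisfies
\[
\frac{\ip{\that}{\ts}_{\bS}}{\|\that\|_{\bS}}=o_P(1),\qquad \|\that-\ts\|_{\bS}^2\ge1-o_P(1),
\]
with the convention $0/0=0$.
\end{corollary}

The estimator need not be sparse. Applying the corollary to $\bS^{-1}\that$ shows that the Euclidean correlation vanishes too. Since $A$ is arbitrary, the ratio of the worst-case risk to $\sigma^2$ exceeds every power of $p$. This is an analogue, for all efficient estimators, of the unbounded risk of the Lasso found in \cite{CMW23}.

\subsection{Inference on a single coordinate}

Fix a coordinate $j$ and a vector $\bb$ with $b_j=1$ and $\|\bb\|_{\bS}\le1$. Let $\PP^{(h)}$ be the law of model \eqref{eq:model} with
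\[
\ts=\bm\vartheta+\frac h{\sqrt n}\,\bb,\qquad \bm\vartheta\sim\pi_s .
\]

\begin{theorem}\label{thm:ci}
Assume (A1), (A2), $\LWE(\lfloor s/\log s\rfloor)$ and $n\to\infty$. Fix $\beta\in(0,1)$ and $L>0$. Suppose that an efficient interval $\mathsf{CI}$ satisfies, for every $M>0$,
\[
\liminf_{p\to\infty}\ \inf_{|h|\le M}\ \PP^{(h)}\Big(\theta_j^*\in\mathsf{CI}\ \text{ and }\ |\mathsf{CI}|\le\frac{2L\tau}{\sqrt n\,\|\bb\|_{\bS}}\Big)\ge1-\beta .
\]
Then $L\ge\Phi^{-1}(1-\beta/2)$.
\end{theorem}

With $\bb=\be_j$, the signals are $(s+1)$-sparse. An efficient interval that is valid over this class therefore has length at least of order $n^{-1/2}$, at every noise level allowed by (A1).

\begin{remark}[Sharpness]
Let $\Sigma_{j|-j}=1/(\bS^{-1})_{jj}$ and $\bb=\Sigma_{j|-j}\bS^{-1}\be_j$, so that $\|\bb\|_{\bS}^2=\Sigma_{j|-j}$. The signals remain sparse if $\bS^{-1}\be_j$ is sparse, as for isotropic and autoregressive designs. The vector $\by-\theta_j^*\bX\bb$ has i.i.d.\ centered Gaussian entries and is independent of $\bX\bb$. Hence Student's interval for the simple regression of $\by$ on $\bX\bb$ has exact coverage for every $\ts$. Under $\PP^{(h)}$, its half-length is
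\[
(1+o_P(1))\,\Phi^{-1}(1-\beta/2)\,\frac{\tau}{\sqrt{n\,\Sigma_{j|-j}}} ,
\]
which matches Theorem~\ref{thm:ci}. This is also the half-length given by the debiased interval of \cite{CMW23} when the Lasso is replaced by the zero estimator.
\end{remark}

\subsection{Performance of exhaustive search}

The barriers above are computational. Bounds of the following kind are known \cite{Ver12}; we include a proof for completeness.

\begin{proposition}\label{prop:bs}
Let $\bS\succ0$, $s\to\infty$ and $(1+\eps)s\le n\le p$. Uniformly over $s$-sparse $\ts\in\R^p$, with probability $1-o(1)$,
\[
\|\that_{\rm BS}-\ts\|_{\bS}\le\sigma\,p^{\frac{s}{n-s}+o(1)} .
\]
If also $\sigma\le p^{-\frac s{n-s}-\eps}$, then the test $\mathbf 1\{\|\by-\bX\that_{\rm BS}\|_2\le2\sigma\sqrt n\}$ distinguishes $\PP_1$ from $\PP_0$ with vanishing errors.
\end{proposition}

For $\sigma=p^{-A}$ with $A$ large, detection, consistent estimation, and intervals polynomially shorter than $n^{-1/2}$ are thus all possible throughout
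\[
(1+\eps)s\le n\le(1-\eps)n_* .
\]
Under the LWE hypothesis, none of them can be obtained efficiently. For small $\eps$ and large $p$, the range is nonempty whenever (A2)(a) holds.

\subsection{Denser signals and the proportional regime}

For estimation, the method applies to any law on integer vectors.

\begin{theorem}\label{thm:entropy}
Assume (A1) and $n\le p$. Let $\ts$ be drawn from an efficiently samplable law $\pi$ on $\{\bt\in\Z^p:\|\bt\|_2\le R\}$, where $1\le R\le p^A$. For $r\ge0$, let
\[
H=-\log\,\sup_{\bv\in\R^p}\pi\big(\{\bt:\|\bt-\bv\|_2\le r\}\big).
\]
Suppose that $n\log(R\sqrt{\log p})\le(1-\eps)H$, and that $\LWE(\ell)$ holds for some $\ell=o(H/\log p)$. Then every efficient estimator satisfies $\PP(\|\that-\ts\|_2\le r)\to0$.
\end{theorem}

We give two examples, both for exact recovery ($r=0$).
\begin{enumerate}
\item For the binary $s$-sparse signals of \cite{GZ22}, recovery is hard for $n\le(2-\eps)\log\binom ps/\log(s\log p)$. The restriction $s\ll\sqrt p$ is not needed here.
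\item Let $s\asymp p$, and let the nonzero entries be uniform on $\{1,\dots,p^K\}$ for an integer $K\ge1$. Recovery is hard if $\limsup n/s<2K/(2K+1)$. For $s=p$ and large $K$, this approaches the threshold $n=p$ of least squares. Exhaustive search succeeds at any ratio $n/p=\delta>0$ if $\sigma=p^{-A}$ with $A>K/\delta$; see Section~\ref{sec:aux}.
\end{enumerate}

\section{Main proof ingredients}

\paragraph{Lifting the torus to a Gaussian design.}
Set
\[
\Delta=(\kappa\log p)^{-1/2}.
\]
Let $\bG\succeq\kappa^{-1}\bI_d$ with $d\le p+1$, and let $\bu\in\T^d$. We define a random vector $\bx=\Lift_{\bG}(\bu)$ one coordinate at a time. Given $x_1,\dots,x_{k-1}$, draw $x_k$ from the grid $\Delta(u_k+\Z)$, with probability proportional to its conditional density under $\N(0,\bG)$. For a matrix $\bU\in\T^{n\times d}$, apply $\Lift_{\bG}$ independently to each row.

\begin{lemma}\label{lem:lift}
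Let $n\le p$ and let $p$ be large. For all $\bu$ and all $\bx\in\Delta(\bu+\Z^d)$,
\begin{equation}\label{eq:pmf}
\PP\big(\Lift_{\bG}(\bu)=\bx\big)=e^{\pm dp^{-6}}\Delta^d\varphi_{\bG}(\bx).
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item[(a)] If $\bU$ is uniform, then $\Lift_{\bG}(\bU)$ is within total variation distance $o(1)$ of a matrix with i.i.d.\ $\N(0,\bG)$ rows.
\item[(b)] If $\bE$ has i.i.d.\ $\N(0,\alpha^2)$ entries with $\alpha\le p^{-2}$, then $\Lift_{\bG}(\bU+\bE)$ and $\Lift_{\bG}(\bU)+\Delta\bE$ are within total variation distance $o(1)$, uniformly over fixed $\bU$.
\item[(c)] For fixed $\bU$ and $\bt\in\R^d$, we have $\E\|\Lift_{\bG}(\bU)\bt\|_2^2\le2n\|\bt\|_{\bG}^2$.
\end{enumerate}
\end{lemma}

\paragraph{A design that loses information.}
Let $\bB\in\Z_q^{n\times\ell}$ and $\bC\in\Z_q^{\ell\times p}$ be independent and uniform, and put
\begin{equation}\label{eq:X0}
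\bX^0=\Lift_{\bS}(\bB\bC/q).
\end{equation}
By Lemma~\ref{lem:lift} and the LWE hypothesis, $\bX^0+\Delta\bE$ looks like a Gaussian design to every efficient procedure. Yet, for every integer vector $\bt$,
\begin{equation}\label{eq:coset}
\bX^0\bt\in\Delta(\bB\bc/q+\Z^n),\qquad\text{where }\bc=\bC\bt\bmod q .
\end{equation}
Thus $\bX^0\bt$ lies in a union of only $q^\ell$ translates of a grid. For $\|\bt\|_2^2=s$, it has roughly $q^\ell(\sqrt s/\Delta)^n$ typical values. Below $n_*$ this is far fewer than the number of signals. The term $\Delta\bE\bt$ separates these signals, but it is hidden by the noise $\sigma\bz$.

\paragraph{Control of the response.}
Counting values is enough for Theorem~\ref{thm:entropy}. For Theorem~\ref{thm:main} we need the law of $\bX^0\bt$, given the design. The next proposition is a Gaussian counterpart of the leftover hash lemma \cite{HILL99}.

\begin{proposition}\label{prop:hash}
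Assume (A1)(a) and (A2), and let $\ell,q$ be as in Theorem~\ref{thm:main}. Let $\bt$ be independent of $(\bB,\bC,\bX^0)$, with $\bt/\sqrt s\sim\pi_s$. Let $\bc'$ be an independent uniform element of $\Z_q^\ell$, and let $\bw'=\Lift_s(\bB\bc'/q)\in\R^n$ be its lift with scalar variance $s$. Then the laws of
\[
(\bB,\bC,\bX^0,\ \bC\bt,\ \bX^0\bt)\qquad\text{and}\qquad(\bB,\bC,\bX^0,\ \bc',\ \bw')
\]
are within total variation distance $o(1)$.
\end{proposition}

So, under the design $\bX^0$, the response behaves like one more lifted LWE column with a fresh secret. A second use of the hypothesis turns all $p+1$ columns into uniform ones, and their lift is the pure-noise model.

\appendix

\section{Preliminaries}

Throughout the appendices, $p$ is sufficiently large.

\subsection{Gaussian sums over grids}

The first lemma is a form of the smoothing bound of \cite{MR07}.

\begin{lemma}\label{lem:sum}
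Let $f$ be a positive multiple of a Gaussian density on $\R^d$, with any mean. Suppose that the diagonal entries of its precision matrix are at most $3\kappa$. Then, for every $\bu$,
\[
\Delta^d\sum_{\bx\in\Delta(\bu+\Z^d)}f(\bx)=e^{\pm dp^{-6}}\int f .
\]
\end{lemma}

\begin{proof}
Let $d=1$, with mean $\mu$ and variance $v\ge1/(3\kappa)$. Poisson summation gives
\[
\Delta\sum_{k\in\Z}\varphi_v\big(\Delta(u+k)-\mu\big)=1+2\sum_{m\ge1}e^{-2\pi^2m^2v/\Delta^2}\cos\big(2\pi m(u-\mu/\Delta)\big).
\]
Since $2\pi^2v/\Delta^2\ge6.5\log p$, the right side is $e^{\pm p^{-6}}$.

For $d>1$, apply this to the last coordinate. Its sum is replaced by its integral, at the cost of a factor $e^{\pm p^{-6}}$. The integral is a Gaussian function of the other coordinates. Its precision matrix is a Schur complement, so its diagonal entries are again at most $3\kappa$. The claim follows by induction.
\end{proof}

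\begin{proof}[Proof of Lemma~\ref{lem:lift}]
Each conditional variance under $\N(0,\bG)$ is at least $1/\kappa$. By Lemma~\ref{lem:sum}, the probability of $x_k$ at step $k$ is $e^{\pm p^{-6}}\Delta$ times its conditional density. Multiplying over $k$ gives \eqref{eq:pmf}.

(a) The output $\bx$ determines $\bu=\bx/\Delta\bmod1$. For uniform $\bu$, it therefore has density $e^{\pm dp^{-6}}\varphi_{\bG}$. The claim follows from $ndp^{-6}\to0$.

(b) Condition on $\bE$, and let $\bxi$ be one of its rows. For this row, both laws are supported on $\Delta(\bu+\bxi+\Z^d)$. We have
\[
\sqrt{\varphi_{\bG}(\bx)\varphi_{\bG}(\bx-\Delta\bxi)}=\varphi_{\bG}(\bx-\Delta\bxi/2)\,e^{-\Delta^2\bxi^\top\bG^{-1}\bxi/8}.
\]
By \eqref{eq:pmf}, Lemma~\ref{lem:sum} and $\kappa\Delta^2\le1$, the Hellinger affinity of the two matrix laws is at least $\exp(-2ndp^{-6}-\|\bE\|_F^2/8)$. This tends to one in probability, because $\E\|\bE\|_F^2=nd\alpha^2\to0$.

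(c) Let $\bx$ be a row, and let $\bg=\bt/\|\bt\|_{\bG}$. Apply Lemma~\ref{lem:sum} to $\varphi_{\bG}(\bx)e^{\pm\ip{\bg}{\bx}}$, for each choice of sign. With \eqref{eq:pmf}, this gives $\E\cosh\ip{\bg}{\bx}\le e^{1/2+2dp^{-6}}\le2$. Now use $\cosh x\ge1+x^2/2$.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $\bt,\bt'\in\{0,\pm1\}^p$ have different supports of the same size. Let $\bO$ be their $2\times2$ Gram matrix for $\ip{\cdot}{\cdot}_{\bS}$, and let $\bx=\Lift_{\bS}(\bu)$. Then, for all $\bu,w,w'$,
\[
\PP\big(\ip{\bx}{\bt}=w,\ \ip{\bx}{\bt'}=w'\big)\le e^{2p^{-5}}\Delta^2\varphi_{\bO}(w,w').
\]
\end{lemma}

\begin{proof}
Choose $j,k$ with $t_j\ne0=t'_j$ and $t'_k\ne0=t_k$. The linear map
\[
J:\ \bx\mapsto\big(\ip{\bx}{\bt},\ \ip{\bx}{\bt'},\ (x_l)_{l\ne j,k}\big)
\]
has determinant $\pm1$. With the first two coordinates fixed, changing $x_l$ moves $\bx$ in the direction
\[
\bv_l=\be_l-t_lt_j\be_j-t'_lt'_k\be_k,\qquad \|\bv_l\|_2^2\le3 .
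\]
As a function of the last $p-2$ coordinates, $\varphi_{\bS}\circ J^{-1}$ is therefore Gaussian, with diagonal precisions $\bv_l^\top\bS^{-1}\bv_l\le3\kappa$. Its integral over these coordinates is $\varphi_{\bO}(w,w')$. Sum \eqref{eq:pmf} over them and apply Lemma~\ref{lem:sum}.
\end{proof}

\subsection{Random sparse vectors}

\begin{lemma}\label{lem:sparse}
Let $\bt/\sqrt s\sim\pi_s$. For every $\bg\in\R^p$,
\begin{equation}\label{eq:mgf}
\E\cosh\ip{\bg}{\bt}\le\exp\Big(\frac sp\,\|\bg\|_2^2\,e^{\|\bg\|_\infty}\Big).
\end{equation}
If (A1)(a) holds and $s\le\sqrt p$, then with probability $1-o(1)$ the vector $\bt$ belongs to
\[
\mathcal G=\Big\{\bt:\ \big|\|\bt\|_{\bS}^2-s\big|\le p^{-1/4}s,\ \ \|\bS\bt\|_\infty\le5\Big\}.
\]
\end{lemma}

\begin{proof}
Let $S$ be the support of $\bt$. A fixed set of size $k$ is contained in $S$ with probability at most $(s/p)^k$. Averaging over the signs and expanding the product gives
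\[
\E\cosh\ip{\bg}{\bt}=\E\prod_{j\in S}\big(1+(\cosh g_j-1)\big)\le\prod_{j=1}^p\Big(1+\frac sp(\cosh g_j-1)\Big).
\]
Then \eqref{eq:mgf} follows from $\cosh x-1\le x^2e^{|x|}$.

Next, $\|\bt\|_{\bS}^2-s=\sum_{j\ne k}\Sigma_{jk}t_jt_k$ has second moment at most $2(s/p)^2\|\bS\|_F^2\le2\kappa s^2/p$. By Chebyshev's inequality, the first condition fails with probability at most $2\kappa/\sqrt p$.

Finally, take $\bg=\frac14(\log p)\bS\be_j$. Since $\|\bS\be_j\|_2^2\le\kappa$ and $\|\bS\be_j\|_\infty\le1$, the right side of \eqref{eq:mgf} is at most $2$. Hence $\PP(|(\bS\bt)_j|>5)\le4p^{-5/4}$. A union bound over $j$ completes the proof.
\end{proof}

\section{Proofs of main results}

\subsection{Control of the response: proof of Proposition~\ref{prop:hash}}

By Lemma~\ref{lem:sparse}, we may replace the law of $\bt$ by its conditional law $\bar\pi$ given $\mathcal G$. The density of $\bar\pi$ with respect to the original law is at most $1+o(1)$. Call the two laws in the proposition $\mathsf P$ and $\mathsf Q$, and write their last two components as $(\bc,\bw)$.

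Under $\mathsf Q$, by \eqref{eq:pmf}, the pair $(\bc,\bw)$ has conditional probability
\begin{equation}\label{eq:nu}
\nu(\bc,\bw)=e^{\pm np^{-6}}q^{-\ell}\prod_{i=1}^n\Delta\varphi_s(w_i),\qquad \bw\in\Delta(\bB\bc/q+\Z^n).
\end{equation}
By \eqref{eq:coset}, $\mathsf P$ is absolutely continuous with respect to $\mathsf Q$, with density
\[
\Lambda=\frac{\bar\pi(\{\bt':\ \bC\bt'=\bc,\ \bX^0\bt'=\bw\})}{\nu(\bc,\bw)} .
\]
Let $\omega=\sqrt{\log s}$ and $\mathcal E=\{\|\bw\|_2^2\le\omega ns\}$. Lemma~\ref{lem:lift}(c) gives $\mathsf P(\mathcal E^c)\le2\kappa/\omega\to0$. It suffices to prove
\begin{equation}\label{eq:goal}
\E_{\mathsf P}[\Lambda\mathbf 1_{\mathcal E}]\le1+o(1).
\end{equation}
Indeed, \eqref{eq:goal} implies $\E_{\mathsf Q}(\Lambda\mathbf 1_{\mathcal E}-1)^2=\E_{\mathsf P}[\Lambda\mathbf 1_{\mathcal E}]-2\mathsf P(\mathcal E)+1\to0$. Consequently,
\[
\E_{\mathsf Q}|\Lambda-1|\le\E_{\mathsf Q}|\Lambda\mathbf 1_{\mathcal E}-1|+\mathsf P(\mathcal E^c)\to0 .
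\]

The left side of \eqref{eq:goal} is the average, over independent $\bt,\bt'\sim\bar\pi$, of
\[
W(\bt,\bt')=\E_{\bB,\bC,\bX^0}\left[\frac{\mathbf 1\{\bC\bt=\bC\bt',\ \bX^0\bt=\bX^0\bt',\ \|\bX^0\bt\|_2^2\le\omega ns\}}{\nu(\bC\bt,\bX^0\bt)}\right].
\]
Call the pair \emph{near} if the supports share at least $(1-\eps/2)s$ indices, and \emph{far} otherwise.

\paragraph{Near pairs.}
On $\mathcal E$, formula \eqref{eq:nu} gives $1/\nu\le2q^\ell(2\pi s/\Delta^2)^{n/2}e^{\omega n/2}$. Therefore
\[
\log W\le1+\ell\log q+\frac n2\Big(\log(s\log p)+\log(2\pi\kappa)+\omega\Big).
\]
We have $\ell\log q=O(s\log p/\log s)=o(s\log(p/s))$ and $\omega=o(\log s)$. By (A2)(b) and \eqref{eq:nstar},
\[
\log W\le(1-\eps+o(1))\,s\log(p/s).
\]
A union bound over subsets of the support of $\bt$ shows that a pair is near with probability at most $(1+o(1))2^s(s/p)^{(1-\eps/2)s}$. Near pairs thus contribute at most $\exp(-(\eps/2-o(1))s\log(p/s))=o(1)$.

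\paragraph{Far pairs.}
Write the Gram matrix of the pair as
\[
\bO=s\begin{pmatrix}1+\delta&\rho\\ \rho&1+\delta'\end{pmatrix},\qquad \rho=\frac{\ip{\bt}{\bt'}_{\bS}}s,\qquad |\delta|,|\delta'|\le p^{-1/4}.
\]
Since $|\ip{\bt}{\bt'}|<(1-\eps/2)s$, the least eigenvalue of $\bO$ is at least $\eps s/(2\kappa)$. Put $c_0=\eps/(4\kappa)$. Then
\[
D:=\frac{\det\bO}{s^2}\ge4c_0^2,\qquad 1-\rho=\frac{\|\bt-\bt'\|_{\bS}^2}{2s}-\frac{\delta+\delta'}2\ge c_0 .
\]
Set $N=(1-\rho)^2-\delta\delta'$, which lies in $(0,5]$. The identity $2+\delta+\delta'-2\rho-D=N$ gives
\[
\frac{\varphi_{\bO}(w,w)}{\varphi_s(w)}=\frac1{\sqrt{2\pi sD}}\exp\Big(-\frac{Nw^2}{2sD}\Big).
\]
This Gaussian function has integral $N^{-1/2}$. Its precision $N/(sD)$ is at most $3\kappa$, because $s\to\infty$.

The vector $\bt-\bt'$ has an entry equal to $\pm1$, so $\bC\bt=\bC\bt'$ with probability exactly $q^{-\ell}$. Condition on $\bB$ and on such a $\bC$. The rows of $\bX^0$ are then independent, and $(\bX^0\bt)_i$ lies in a fixed grid $\Delta(u_i+\Z)$. Drop the norm constraint, and use \eqref{eq:nu} and Lemmas~\ref{lem:pair} and~\ref{lem:sum}. We obtain
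\begin{align*}
W(\bt,\bt')&\le q^{-\ell}\cdot q^\ell e^{np^{-6}}\bigg(\sup_u\sum_{w\in\Delta(u+\Z)}\frac{e^{2p^{-5}}\Delta^2\varphi_{\bO}(w,w)}{\Delta\varphi_s(w)}\bigg)^n\\
&\le(1+o(1))\,N^{-n/2}.
\end{align*}
By (A2), $n|\delta\delta'|\le n/\sqrt p\to0$. Also $-\log(1-\rho)\le\rho/(1-\rho)\le|\rho|/c_0$. Hence, uniformly over far pairs,
\[
W(\bt,\bt')\le(1+o(1))\exp\big(\lambda|\ip{\bS\bt}{\bt'}|\big),\qquad \lambda=\frac n{c_0s}.
\]

Note that $\lambda\le2\log p/(c_0\log\log p)=o(\log p)$. Fix $\bt\in\mathcal G$, and let $\bt'$ have the unconditioned law. Apply \eqref{eq:mgf} with $\bg=2\lambda\bS\bt$. The exponent on its right side is at most
\[
4\kappa^2\lambda^2e^{10\lambda}s^2/p\le p^{-2\eps+o(1)}\to0 .
\]
For any random variable $V$,
\[
\E e^{|V|}\le1+2\E|\sinh V|\le1+\sqrt{2(\E\cosh2V-1)} .
\]
Taking $V=\lambda\ip{\bS\bt}{\bt'}$ shows that far pairs contribute at most $1+o(1)$. This proves \eqref{eq:goal}.\qed

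\subsection{Hardness of detection: proof of Theorem~\ref{thm:main}}\label{sec:pfmain}

We define two efficient randomized maps from $\bU=[\bU_1,\bu_2]\in\T^{n\times(p+1)}$ to data sets. Here $\bu_2$ is the last column. Both maps set $\bX=\Lift_{\bS}(\bU_1)$ and draw $\bz\sim\N(0,\bI_n)$. They differ in the response:
\[
F_1:\ \ \by=\bX\bt/\sqrt s+\sigma\bz,\quad \bt/\sqrt s\sim\pi_s;\qquad\qquad F_0:\ \ \by=\Lift_s(\bu_2)/\sqrt s+\sigma\bz .
\]

\paragraph{Uniform input.}
If $\bU$ is uniform, Lemma~\ref{lem:lift}(a) shows that $F_1(\bU)$ and $F_0(\bU)$ are within total variation distance $o(1)$ of $\PP_1$ and $\PP_0$, respectively.

\paragraph{LWE input.}
Now let
\begin{equation}\label{eq:matrixlwe}
\bU=\bB[\bC,\bc']/q+[\bE,\bxi]\ \bmod1,
\end{equation}
where $[\bE,\bxi]$ has i.i.d.\ $\N(0,\alpha^2)$ entries. Write $\approx$ for total variation distance $o(1)$. With $\bX^0$ and $\bw'$ as in Proposition~\ref{prop:hash},
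\begin{align*}
F_1(\bU)&\approx\big(\bX^0+\Delta\bE,\ \ (\bX^0+\Delta\bE)\bt/\sqrt s+\sigma\bz\big)\\
&\approx\big(\bX^0+\Delta\bE,\ \ \bX^0\bt/\sqrt s+\sigma\bz\big)\\
&\approx\big(\bX^0+\Delta\bE,\ \ \bw'/\sqrt s+\sigma\bz\big)\\
&\approx\big(\bX^0+\Delta\bE,\ \ (\bw'+\Delta\bxi)/\sqrt s+\sigma\bz\big)\ \approx\ F_0(\bU).
\end{align*}
The first and last steps use Lemma~\ref{lem:lift}(b), conditionally on $(\bB,\bC,\bc')$. The third step is Proposition~\ref{prop:hash}. For the second and fourth, condition on everything except $\bz$. Shifting $\sigma\bz$ by $\bv$ changes its law by at most $\|\bv\|_2/\sigma$ in total variation. In both steps, $\E\|\bv\|_2/\sigma\le\alpha\sqrt n/\sigma\le p^{-3/2}$.

\paragraph{The distinguisher.}
On input $\bU$, output $\psi(F_1(\bU))$ or $1-\psi(F_0(\bU))$, each with probability $1/2$. For input \eqref{eq:matrixlwe}, the output has mean $\frac12+o(1)$. For uniform input, its mean is $\frac12+\frac12(\PP_1(\psi=1)-\PP_0(\psi=1))+o(1)$. The two means differ by at least $\gamma/2-o(1)$.

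For $0\le k\le p+1$, let $\bU^{(k)}$ have its first $k$ columns as in \eqref{eq:matrixlwe} and its other columns uniform. For some $k\ge1$, the means under $\bU^{(k)}$ and $\bU^{(k-1)}$ differ by at least $(\gamma/2-o(1))/(p+1)$. Given an LWE challenge $(\bB,\bv)$, put $\bv$ in column $k$. Generate the earlier columns from $\bB$, with fresh secrets and noise, and the later columns uniformly. The resulting matrix has the law of $\bU^{(k)}$ or $\bU^{(k-1)}$, according to the type of challenge. This gives the stated advantage.

Finally, $\alpha q\ge p\ge\sqrt\ell$, so these parameters are covered by $\LWE(\ell)$.\qed

\subsection{Hardness of estimation: proof of Corollary~\ref{cor:est}}

Since $n_*\to\infty$, Theorem~\ref{thm:main} applies to $n+2$ observations, with $\eps/2$ in place of $\eps$. Compute $\that$ from the first $n$ of them, and replace it by $\be_1$ if it is zero. Let $\psi=1$ if
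\[
y_{n+1}\ip{\bx_{n+1}}{\that}\cdot y_{n+2}\ip{\bx_{n+2}}{\that}>0 .
\]
Clearly $\PP_0(\psi=1)=1/2$. Under $\PP_1$, given $\that$ and $\ts$, the two pairs $(y_i,\ip{\bx_i}{\that})$ are independent, centered and Gaussian, with correlation
\[
\varrho=\frac{\ip{\that}{\ts}_{\bS}}{\|\that\|_{\bS}(\|\ts\|_{\bS}^2+\sigma^2)^{1/2}} .
\]
The sign of the product within each pair has mean $\frac2\pi\arcsin\varrho$. Thus
\[
\PP_1(\psi=1)=\frac12+\frac2{\pi^2}\E(\arcsin\varrho)^2 ,
\]
and Theorem~\ref{thm:main} gives $\varrho=o_P(1)$. By Lemma~\ref{lem:sparse}, $\|\ts\|_{\bS}=1+o_P(1)$. As $\sigma\le1$, the first claim follows. The second follows from $\|\that-\ts\|_{\bS}^2\ge\|\ts\|_{\bS}^2-\ip{\that}{\ts}_{\bS}^2/\|\that\|_{\bS}^2$.\qed

\subsection{Inference on a single coordinate: proof of Theorem~\ref{thm:ci}}

Put $\varsigma=\tau/\|\bb\|_{\bS}$. It is bounded, since $\|\bb\|_{\bS}^2\ge1/\kappa$. Fix $M$, and define an efficient test as follows. Given $(\bX,\by)$, draw $h$ uniformly from $[-M,M]$. Compute $I=\sqrt n\,\mathsf{CI}$ from the data $(\bX,\tilde\by)$, where $\tilde\by=\by+h\bX\bb/\sqrt n$. Output $1$ if $h\in I$ and $|I|\le2L\varsigma$.

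Under $\PP_1$, the modified data have law $\PP^{(h)}$, and $\vartheta_j=0$ with probability $1-s/p$. The test therefore outputs $1$ with probability at least $1-\beta-o(1)$.

Under $\PP_0$, we have $\tilde\by=h\bX\bb/\sqrt n+\tau\bz$. Given $\bX$ and $h$,
\[
\hat h:=\frac{\sqrt n\,\ip{\bX\bb}{\tilde\by}}{\|\bX\bb\|_2^2}\sim\N(h,\hat\varsigma^2),\qquad \hat\varsigma^2=\frac{n\tau^2}{\|\bX\bb\|_2^2},
\]
and $\hat\varsigma/\varsigma\to1$ in probability. Given $\bX$, the part of $\tilde\by$ orthogonal to $\bX\bb$ is independent of $(h,\hat h)$. Condition on this part, on $\bX$, and on the internal randomness of $\mathsf{CI}$. Then $I$ is a function of $\hat h$, and the probability of output $1$ is
\[
\frac1{2M}\int_{\R}\int_{-M}^M\mathbf 1\{h\in I(\hat h),\ |I(\hat h)|\le2L\varsigma\}\,\varphi_{\hat\varsigma^2}(\hat h-h)\,dh\,d\hat h .
\]
The inner integral is at most $2\Phi(L\varsigma/\hat\varsigma)-1$. Using this for $|\hat h|\le M+\sqrt M$, we bound the whole expression by
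\[
(1+M^{-1/2})\big(2\Phi(L\varsigma/\hat\varsigma)-1\big)+2\Phi(-\sqrt M/\hat\varsigma).
\]
Apply Theorem~\ref{thm:main}, let $p\to\infty$, and then let $M\to\infty$. We get $1-\beta\le2\Phi(L)-1$.\qed

\subsection{Denser signals: proof of Theorem~\ref{thm:entropy}}

Take $\alpha=p^{-2A-2}$ and $q=\lceil p^{2A+3}\rceil$. Since $H\le p\log(2R+1)$, we have $\ell\le p$, and so $\alpha q\ge\sqrt\ell$.

On input $\bU\in\T^{n\times p}$, form $\bX=\Lift_{\bS}(\bU)$ and draw $\bt\sim\pi$. Output $1$ if
\[
\|\that(\bX,\bX\bt+\sigma\bz)-\bt\|_2\le r .
\]
For uniform $\bU$, this happens with the success probability of the estimator, up to $o(1)$. By $\LWE(\ell)$ and the column-by-column argument of Section~\ref{sec:pfmain}, it suffices to show that it happens with probability $o(1)$ when $\bU=\bB\bC/q+\bE\bmod1$.

By Lemma~\ref{lem:lift}(b) and $\alpha\sqrt nR/\sigma\to0$, we may replace the data by $(\bX^0+\Delta\bE,\ \bX^0\bt+\sigma\bz)$. Let $\omega=\log\log p$. Let $\mathcal W$ be the set of points of $\bigcup_{\bc}\Delta(\bB\bc/q+\Z^n)$ with norm at most $R\sqrt{\omega\kappa n}$. By \eqref{eq:coset} and Lemma~\ref{lem:lift}(c), $\bX^0\bt\in\mathcal W$ with probability at least $1-2/\omega$.

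A ball of radius $\varrho\sqrt n$ has volume at most $(2\pi e)^{n/2}\varrho^n$. Placing a cube of side $\Delta$ around each point of a grid gives
\[
|\mathcal W|\le q^\ell\Big(\frac{\sqrt{2\pi e}\,(R\sqrt{\omega\kappa}+\Delta)}{\Delta}\Big)^n .
\]
Hence
\[
\log|\mathcal W|\le o(H)+(1+o(1))\,n\log(R\sqrt{\log p})\le(1-\eps+o(1))H .
\]
Condition on $(\bB,\bC,\bX^0,\bE,\bz)$ and on the internal randomness of $\that$, all of which are independent of $\bt$. On the event $\bX^0\bt\in\mathcal W$, the estimator takes at most $|\mathcal W|$ values. Each value is within distance $r$ of $\bt$ with probability at most $e^{-H}$. The probability of output $1$ is therefore at most $2/\omega+|\mathcal W|e^{-H}+o(1)\to0$.\qed

\section{Auxiliary results and proofs}\label{sec:aux}

We use the small-ball bound
\begin{equation}\label{eq:ball}
\PP\big(\|\bg\|_2\le\varrho\sqrt m\big)\le(\varrho\sqrt e)^m,\qquad \bg\sim\N(0,\bI_m),
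\end{equation}
which follows from the volume bound above.

\begin{proof}[Proof of Proposition~\ref{prop:bs}]
Let $\bm G=\bX\bS^{-1/2}$ and $\bv=\bS^{1/2}(\that_{\rm BS}-\ts)$. By \eqref{eq:bs}, $\|\bm G\bv\|_2\le2\sigma\|\bz\|_2\le4\sigma\sqrt n$ with probability $1-o(1)$. The vector $\bv$ lies in one of at most $p^s$ fixed subspaces, each of dimension at most $s+1$.

Let $M=2+2\sqrt{\log p}$. By the standard tail bound for Gaussian operator norms, $\bm G$ has norm at most $M\sqrt n$ on all these subspaces, except with probability $p^{-s}$. Let
\[
\varrho=\big(p^{s+1}(3M)^{s+1}4^n\big)^{-1/(n-s-1)}=p^{-\frac s{n-s}-o(1)} .
\]
Take a $(\varrho/M)$-net of the unit sphere of each subspace, with at most $(3M/\varrho)^{s+1}$ points. By \eqref{eq:ball}, the probability that some net point has image of norm at most $2\varrho\sqrt n$ is at most
\[
p^s(3M/\varrho)^{s+1}(4\varrho)^n=1/p .
\]
Outside these events, $\|\bm G\bv\|_2\ge\varrho\sqrt n\,\|\bv\|_2$. This gives $\|\bv\|_2\le4\sigma/\varrho$, which is the first claim.

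Under $\PP_1$, the minimal residual is at most $\sigma\|\bz\|_2\le2\sigma\sqrt n$ with probability $1-o(1)$. Under $\PP_0$, the distance from $\by$ to the span of any $s$ columns has the law of $\tau\|\bg\|_2$, with $\bg\sim\N(0,\bI_{n-s})$. By \eqref{eq:ball} and $\tau\ge1$, the test outputs $1$ with probability at most
\[
p^s\big(2\sigma\sqrt{en/(n-s)}\big)^{n-s}\le\big(O(p^{-\eps})\big)^{n-s}\to0 .\qedhere
\]
\end{proof}

\paragraph{Exhaustive search for integer signals.}
In the second example after Theorem~\ref{thm:entropy}, there are at most $(p^K+1)^p$ candidates. If $\|\bz\|_2\le2\sqrt n$, a candidate $\bt\ne\ts$ can fit the data as well as $\ts$ only if $\|\bX(\bt-\ts)\|_2\le4\sigma\sqrt n$. Since $\|\bt-\ts\|_{\bS}^2\ge1/\kappa$, the bound \eqref{eq:ball} shows that this has probability at most $(4\sigma\sqrt{e\kappa})^n$. For $n=\delta p$ and $\sigma=p^{-A}$ with $A\delta>K$, the union bound tends to zero.

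\begin{thebibliography}{99}\small
\bibitem{BEH22} A.~S. Bandeira, A.~El Alaoui, S.~B. Hopkins, T.~Schramm, A.~S. Wein and I.~Zadik. The Franz--Parisi criterion and computational trade-offs in high dimensional statistics. \emph{NeurIPS}, 2022.
\bibitem{BLT18} P.~C. Bellec, G.~Lecu\'e and A.~B. Tsybakov. Slope meets Lasso: improved oracle bounds and optimality. \emph{Ann. Statist.} 46, 2018.
\bibitem{BB20} M.~Brennan and G.~Bresler. Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}, 2020.
\bibitem{BRST21} J.~Bruna, O.~Regev, M.~J. Song and Y.~Tang. Continuous LWE. \emph{STOC}, 2021.
\bibitem{BDT24} R.-D. Buhai, J.~Ding and S.~Tiegel. Computational-statistical gaps for improper learning in sparse linear regression. \emph{COLT}, 2024.
\bibitem{CMW23} M.~Celentano, A.~Montanari and Y.~Wei. The Lasso with general Gaussian designs with applications to hypothesis testing. \emph{Ann. Statist.} 51, 2023.
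\bibitem{CMW20} M.~Celentano, A.~Montanari and Y.~Wu. The estimation error of general first order methods. \emph{COLT}, 2020.
\bibitem{CRPW12} V.~Chandrasekaran, B.~Recht, P.~A. Parrilo and A.~S. Willsky. The convex geometry of linear inverse problems. \emph{Found. Comput. Math.} 12, 2012.
\bibitem{DT09} D.~L. Donoho and J.~Tanner. Counting faces of randomly projected polytopes when the projection radically lowers dimension. \emph{J. Amer. Math. Soc.} 22, 2009.
\bibitem{GZ22} D.~Gamarnik and I.~Zadik. Sparse high-dimensional linear regression. Estimating squared error and a phase transition. \emph{Ann. Statist.} 50, 2022.
\bibitem{GPV08} C.~Gentry, C.~Peikert and V.~Vaikuntanathan. Trapdoors for hard lattices and new cryptographic constructions. \emph{STOC}, 2008.
\bibitem{GKPV10} S.~Goldwasser, Y.~T. Kalai, C.~Peikert and V.~Vaikuntanathan. Robustness of the learning with errors assumption. \emph{ICS}, 2010.
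\bibitem{GVV22} A.~Gupte, N.~Vafa and V.~Vaikuntanathan. Continuous LWE is as hard as LWE \& applications to learning Gaussian mixtures. \emph{FOCS}, 2022.
\bibitem{GVV24} A.~Gupte, N.~Vafa and V.~Vaikuntanathan. Sparse linear regression and lattice problems. \emph{TCC}, 2024.
\bibitem{HILL99} J.~H{\aa}stad, R.~Impagliazzo, L.~A. Levin and M.~Luby. A pseudorandom generator from any one-way function. \emph{SIAM J. Comput.} 28, 1999.
\bibitem{ITV10} Y.~I. Ingster, A.~B. Tsybakov and N.~Verzelen. Detection boundary in sparse regression. \emph{Electron. J. Stat.} 4, 2010.
\bibitem{KKMR24} J.~Kelner, F.~Koehler, R.~Meka and D.~Rohatgi. Lasso with latents: efficient estimation, covariate rescaling, and computational-statistical gaps. \emph{COLT}, 2024.
\bibitem{Kle00} P.~Klein. Finding the closest lattice vector when it's unusually close. \emph{SODA}, 2000.
\bibitem{MP13} D.~Micciancio and C.~Peikert. Hardness of SIS and LWE with small parameters. \emph{CRYPTO}, 2013.
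\bibitem{MR07} D.~Micciancio and O.~Regev. Worst-case to average-case reductions based on Gaussian measures. \emph{SIAM J. Comput.} 37, 2007.
\bibitem{PRS17} C.~Peikert, O.~Regev and N.~Stephens-Davidowitz. Pseudorandomness of Ring-LWE for any ring and modulus. \emph{STOC}, 2017.
\bibitem{PW08} C.~Peikert and B.~Waters. Lossy trapdoor functions and their applications. \emph{STOC}, 2008.
\bibitem{RXZ21} G.~Reeves, J.~Xu and I.~Zadik. The all-or-nothing phenomenon in sparse linear regression. \emph{Math. Stat. Learn.} 3, 2021.
\bibitem{Reg09} O.~Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM} 56, 2009.
\bibitem{Ver12} N.~Verzelen. Minimax risks for sparse regressions: ultra-high dimensional phenomenons. \emph{Electron. J. Stat.} 6, 2012.
\bibitem{WV12} Y.~Wu and S.~Verd\'u. Optimal phase transitions in compressed sensing. \emph{IEEE Trans. Inform. Theory} 58, 2012.
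\bibitem{XH26} J.~Xie and D.~Huang. Linear functional testing with general loadings in sparse regression: separation rates and computational barriers. arXiv:2605.21360, 2026.
\bibitem{ZG18} I.~Zadik and D.~Gamarnik. High dimensional linear regression using lattice basis reduction. \emph{NeurIPS}, 2018.
\bibitem{ZWJ14} Y.~Zhang, M.~J. Wainwright and M.~I. Jordan. Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. \emph{COLT}, 2014.
\end{thebibliography}

\end{document}
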